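\documentclass[11pt]{amsart}
\usepackage[margin=1.19in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{conv}{Convention}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Pp}{\mathbb P}
\newcommand{\Ll}{\mathbb L}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\rk}{\operatorname{rk}}

\title{Rational surfaces without algebraic mirrors}
\author{Claude}
\date{Autonomous unpublished manuscript}

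\begin{document}

\begin{abstract}
The smooth projective surfaces whose quantum connection is not of geometric origin are determined: they are the rational surfaces with $K^2<0$. For these surfaces, which include toric ones, no mirror map makes the small quantum $D$-module algebraic.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{A brief history}
Let $X$ be a smooth complex projective variety. A basic question in mirror symmetry, going back to Givental \cite{Giv1}, is whether the quantum differential equation of $X$ is solved by oscillating integrals $\int e^{W/z}\omega$ of a function $W$ on a mirror space $Y$. In its algebraic form, the question asks for $Y$ to be a variety and $W$ a regular function. The answer is yes for toric varieties with $-K_X$ nef \cite{Giv2,Ir2} and in many other examples. It is conjectured to be yes for all Fano varieties; see \cite{Gol}. A weaker expectation is that the small quantum $D$-module becomes algebraic after a transcendental change of variables, the mirror map, as happens for the quintic threefold.

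When $-K_X$ is not nef, the known mirror theorems are of a different nature. The Laurent polynomial attached to a toric variety then has too many critical points, and the extra ones are removed by a completion \cite{Ir1,CCIT}. Iritani showed that the resulting isomorphism with the quantum $D$-module diverges \cite{Ir1}. Hong and Kim \cite{HK} likewise retain only some critical points for non-toric blow-ups of surfaces. These results leave open whether a better algebraic mirror exists. For a Hirzebruch surface, for example, one does, since the surface can first be deformed to a Fano surface.

There is a parallel story in homological mirror symmetry. Auroux, Katzarkov and Orlov \cite{AKO} showed that the mirror of a del Pezzo surface is a rational elliptic surface with a fiber of type $I_{K^2}$ removed. For rational surfaces of negative degree there are topological and symplectic Lefschetz fibrations which play the role of mirrors, studied by Harder and Thompson \cite{HT} and by Hacking and Keating \cite{HaKe}. Doran and Thompson \cite{DT} expected that such genus one fibrations need not compactify to rational elliptic surfaces. This concerns one candidate mirror, however. It does not exclude mirrors of higher dimension, or mirrors whose cohomology contains the quantum connection only as a subquotient.

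In this paper we answer both forms of the question in the negative, and we determine the surfaces for which the first form fails. To our knowledge, these are the first smooth projective varieties whose quantum connection is shown not to be of geometric origin.

\subsection{Geometric origin of the quantum connection}
Put $\zeta=1/z$. Let $Y$ be a smooth quasi-projective variety and $W$ a regular function on it. The twisted de Rham cohomology groups
\[
\cG^j(Y,W)=\mathbb H^j\big(Y,(\Omega_Y^\bullet[\zeta^{\pm1}],\,d+\zeta\,dW\wedge)\big)
\]
are algebraic connections on the $\zeta$-line $\Gm$. Their solutions are the oscillating integrals of $W$.

\begin{defn}\label{d:geo}
An algebraic connection on $\Gm$ is \emph{of geometric origin} if each of its irreducible constituents is a constituent of some $\cG^j(Y,W)$.
\end{defn}

No condition is imposed on $\dim Y$ or on the singularities of $W$. By the K\"unneth formula, this class of connections is closed under tensor products. It contains the rank one connections $\zeta^a$ for $a\in\mathbb Q$ (take $W=x^k$). The usual normalizations by powers of $z$ therefore play no role.

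\begin{conv}
Quantum cohomology means its even part. We write $\cU\subset H^{\rm even}(X,\C)$ for the interior of the domain of absolute convergence of the big quantum product $\star_\tau$. For $\tau\in\cU$, we write $U_\tau$ for quantum multiplication by the Euler vector field, and $\cQ_\tau$ for the quantum connection on $\Gm$ (see Section~\ref{s:setup}). The set of $\tau\in\cU$ where $U_\tau$ has distinct eigenvalues is denoted by $\cU^\circ$.
\end{conv}

\begin{thm}\label{t:A}
Let $X$ be a smooth projective surface.
\begin{enumerate}
\item If $X$ is rational and $K_X^2<0$, then $\cQ_\tau$ is not of geometric origin for any $\tau\in\cU^\circ$. Such $\tau$ form dense open subsets of the nonempty sets $\cU$ and $\cU\cap H^2(X,\C)$.
\item In all other cases, $\cQ_\tau$ is of geometric origin for every $\tau$ in a nonempty open subset of $H^2(X,\C)$.
\end{enumerate}
\end{thm}

The second result excludes all algebraic families of connections, geometric or not.

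\begin{thm}\label{t:B}
Let $X$ be a rational surface with $K_X^2<0$. Let $B$ be a smooth algebraic variety and $\cN$ an algebraic vector bundle with flat connection on $B\times\Gm$. Then the set of $\tau\in\cU\cap H^2(X,\C)$ such that $\cQ_\tau$ is a subquotient of $\cN|_{\{b\}\times\Gm}$ for some $b\in B$ has measure zero.
\end{thm}

In particular, there is no open set of parameters on which the small quantum connection is the pullback of an algebraic flat connection by a holomorphic mirror map.

\begin{rmk}
We add some comments on the scope of these results.
\begin{enumerate}
\item They apply to $\Pp^2$ blown up in at least ten points, and to every smooth projective toric surface whose fan has at least thirteen rays. Quantum connections which are not of geometric origin occur for toric varieties of every dimension $\ge2$ (Corollary~\ref{c:toric}).
\item The same obstruction rules out an algebraic homological mirror of any dimension (Theorem~\ref{t:C}).
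\item They do not bear on the conjecture for Fano varieties, nor on the existence of formal, non-archimedean or symplectic mirrors.
\end{enumerate}
\end{rmk}

The proofs rest on a rank two local system contained in the Laplace transform of $\cQ_\tau$. We compute its monodromy by degenerating the quantum product in two ways. It has unipotent local monodromies, and the one at infinity is the $K_X^2$-th power of one at a finite point. In a variation of Hodge structure a negative power cannot occur.

\section{Statements of main results}

\subsection{The quantum connection and its Laplace transform}\label{s:setup}
Let $X$ be a surface. Let $V=H^{\rm even}(X,\C)$, with Poincar\'e pairing $(\ ,\ )$. Write $p$ for the point class and $c=c_1(X)$. The grading operator $\mu$ acts on $H^0,H^2,H^4$ by $-1,0,1$. For $\tau=t_0+\tau_2+t_4p$ with $\tau_2\in H^2$, we have $U_\tau=(t_0+c-t_4p)\star_\tau$. The operator $U_\tau$ is self-adjoint and $\mu$ is skew-adjoint. The quantum connection is
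\[
\cQ_\tau=V\otimes\C[\zeta^{\pm1}],\qquad \nabla_{\partial_\zeta}=\partial_\zeta+U_\tau-\mu/\zeta .
\]

Its Laplace transform is governed by the equation
\begin{equation}\label{e:second}
(U_\tau-\lambda)\,\partial_\lambda f=\mu f
\end{equation}
for a $V$-valued function $f$ of $\lambda$. The constant functions with values in $H^2=\ker\mu$ are solutions.

\begin{defn}
Let $\Ll_\tau$ be the local system of solutions of \eqref{e:second} modulo these constants. It has rank two and is defined on the complement of the spectrum of $U_\tau$.
\end{defn}

Explicitly, put $R=(U_\tau-\lambda)^{-1}$ and write $f\equiv x\cdot1+y\cdot p$ modulo $H^2$. Then $\Ll_\tau$ is the solution sheaf of
\begin{equation}\label{e:rank2}
\partial_\lambda\begin{pmatrix}x\\y\end{pmatrix}=
\begin{pmatrix}-(R1,p)&(Rp,p)\\-(R1,1)&(R1,p)\end{pmatrix}
\begin{pmatrix}x\\y\end{pmatrix}.
\end{equation}
The matrix is traceless, so the monodromy lies in $\SL_2(\C)$ and $\Ll_\tau$ is self-dual.

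Equation \eqref{e:second} is compatible with the equations $\partial_\alpha f=-\alpha\star_\tau\partial_\lambda f$ in the directions $\alpha\in V$. This is the flatness of the second structure connection \cite{Dub,Man}. The constants in $H^2$ solve these equations too. Hence the $\Ll_\tau$ form a single local system on $\{(\tau,\lambda):\det(U_\tau-\lambda)\ne0\}$. We refer to this fact as \emph{isomonodromy}.

Let $\mathcal A=\C\langle\lambda,\partial_\lambda\rangle$ be the Weyl algebra. We identify it with $\C\langle\zeta,\partial_\zeta\rangle$ by
\[
\lambda=\partial_\zeta,\qquad \partial_\lambda=-\zeta .
\]
Every algebraic connection on $\Gm$ is then a holonomic $\mathcal A$-module. The connections $\cG^j(Y,W)$ are obtained from the Gauss--Manin systems $\mathcal H^k(W_+\mathcal O_Y)$ on the $\lambda$-line by inverting $\zeta$. Recall that the restriction of a simple holonomic module to a Zariski open subset of either line is simple or zero. If it is nonzero, it determines the module.

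\begin{lem}\label{l:FL}
Suppose that $\Ll_\tau$ is irreducible. Then the $\mathcal A$-module $\cQ_\tau$ has a simple constituent $\mathcal S_\tau$ which is given by the system \eqref{e:rank2} away from the spectrum of $U_\tau$. Every other simple constituent is either $\C[\lambda]$ or supported at a point of the $\lambda$-line.
\end{lem}

\begin{proof}
The elements $e_v=\zeta^{-1}v$ of $\cQ_\tau$ depend linearly on $v\in V$ and satisfy
\[
\partial_\lambda e_{U_\tau v}-\lambda\,\partial_\lambda e_v=-e_{\mu v}.
\]
Let $\mathcal P$ be the $\mathcal A$-module with these generators and relations. The map $\mathcal P\to\cQ_\tau$ becomes an isomorphism after inverting $\zeta$. Its kernel and cokernel are thus sums of copies of $\C[\partial_\zeta]=\C[\lambda]$.

Away from the spectrum, $\mathcal P$ is a connection of rank $\dim V$. The assignment $e_v\mapsto(f,v)$ is a solution of $\mathcal P$ exactly when $f$ satisfies \eqref{e:second}. The image of $\mu$ is spanned by $1$ and $p$. So $e_1$ and $e_p$ span a subconnection, which is \eqref{e:rank2}, and the quotient connection is trivial.
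\end{proof}

\subsection{The monodromy theorem}
Let $X_r$ be the blow-up of $\Pp^2$ in $r$ distinct points. A rational surface $X$ is deformation equivalent either to $\Pp^1\times\Pp^1$ or to $X_r$ with $r=9-K_X^2$. Gromov--Witten invariants are deformation invariant, so it suffices to treat these surfaces.

A \emph{positive loop} about a puncture of $\Pp^1$ is a loop which follows a path to a point near the puncture, circles it once counterclockwise in a local coordinate, and returns along the same path. Given a basis $(f_1,f_2)$ of a fiber of a rank two local system, we say that a loop \emph{acts by $T^k$} if it continues $(f_1,f_2)$ to $(f_1,f_2+kf_1)$.

\begin{thm}\label{t:mon}
Let $X=X_r$. The sets $\cU^\circ$ and $\cU^\circ\cap H^2$ are nonempty and connected, and they are dense in $\cU$ and $\cU\cap H^2$. For $\tau\in\cU^\circ$, a fiber of $\Ll_\tau$ has a basis with the following properties.
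\begin{enumerate}
\item The monodromy group is contained in $\SL_2(\Z)$ and is Zariski dense in $\SL_2$.
\item The local monodromy at each of the $r+3$ eigenvalues is unipotent and nontrivial.
\item There are positive loops about $r$ of the eigenvalues which act by $T$, and there is a positive loop about $\infty$ which acts by $T^{9-r}$.
\end{enumerate}
\end{thm}

This is the monodromy of the genus one fibrations in \cite{AKO,HT}. It is also what Gamma conjecture II predicts; that conjecture is proved for $r\le8$ in \cite{HKLS}, and the monodromy contributed by an exceptional divisor is studied in \cite{MX}. We give a direct proof for all $r$ in Section~\ref{s:proof}. Before that we derive Theorem~\ref{t:A}(1).

\subsection{Period maps}
The monodromy of a rank two local system acts by M\"obius transformations on the ratio $w=\varphi(f_2)/\varphi(f_1)$, where $\varphi$ is a linear form on the fiber. In this action $T^k$ is the translation $w\mapsto w+k$.

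\begin{defn}
A \emph{period map} for a rank two local system on a punctured curve is a multivalued holomorphic map $w$ to $\Pp^1$ which transforms by this action and takes values in a monodromy invariant open round disc $D\subset\Pp^1$.
\end{defn}

Both parts of the next lemma are classical facts of Hodge theory.

\begin{lem}\label{l:period}
Let $\Ll$ be an irreducible rank two local system on a Zariski open subset of the $\lambda$-line.
\begin{enumerate}
\item Suppose that $\Ll$ is generically a constituent of $R^kW_*\C$ for some $(Y,W)$, and that its monodromy group contains a nontrivial unipotent element. Then $\Ll$ has a period map.
\item Suppose that $\Ll$ has a period map, and that a positive loop about some puncture acts by $T^k$ with $k\in\R\setminus\{0\}$. Then $D=\{k\im w>a\}$ for some $a\in\R$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) On a Zariski open set, $R^kW_*\C$ underlies a graded polarizable variation of mixed Hodge structure \cite{Sai}. By \cite[\S1]{Del}, each of its irreducible constituents underlies a polarized complex variation of Hodge structure. For $\Ll$ the polarization is a flat Hermitian form. It is indefinite, because it is preserved by a nontrivial unipotent element. Hence there are exactly two Hodge components. The top one is a holomorphic line subbundle on which the form is definite. The lines on which the form has that sign make up an invariant round disc, and we obtain a period map. It extends over the finitely many points removed, by the removable singularity theorem and the maximum principle.

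(2) Since $D$ is invariant under a real translation, it is a half-plane $\{\epsilon k\im w>a\}$ with $\epsilon=\pm1$. Near the puncture, the function $\exp(2\pi i\epsilon w/k)$ is single-valued, bounded and nowhere zero. Its winding number about the puncture is $\epsilon$. It extends holomorphically over the puncture, so this winding number is nonnegative.
\end{proof}

\begin{cor}\label{c:noperiod}
Let $r\ge10$ and $\tau\in\cU^\circ$. Then $\Ll_\tau$ has no period map on any Zariski open set, and $\cQ_\tau$ is not of geometric origin.
\end{cor}

\begin{proof}
By Theorem~\ref{t:mon}(3) and Lemma~\ref{l:period}(2), the disc $D$ would be both an upper and a lower half-plane. So there is no period map.

Let $\mathcal S_\tau$ be as in Lemma~\ref{l:FL}. Then $\mathcal S_\tau[\zeta^{-1}]$ is an irreducible constituent of the connection $\cQ_\tau$. If it were a constituent of some $\cG^j(Y,W)$, then $\mathcal S_\tau$ would be a constituent of a Gauss--Manin system of $W$. Thus $\Ll_\tau$ would generically be a constituent of some $R^kW_*\C$. This contradicts Lemma~\ref{l:period}(1).
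\end{proof}

This proves Theorem~\ref{t:A}(1). A toric surface with $n$ rays has $K^2=12-n$, so it applies whenever $n\ge13$.

\begin{cor}\label{c:toric}
In each dimension $\ge2$ there is a smooth projective toric variety whose small quantum connection, at a general parameter, is not of geometric origin.
\end{cor}

\begin{proof}
Take $X\times\Pp^k$, where $X$ is a toric surface with $K_X^2<0$. Its small quantum connection is $\cQ^X\otimes\cQ^{\Pp^k}$. By the mirror theorem \cite{Giv2,Ir2}, both $\cQ^{\Pp^k}$ and its dual are of geometric origin. Now $\cQ^X$ is a direct summand of $(\cQ^X\otimes\cQ^{\Pp^k})\otimes(\cQ^{\Pp^k})^\vee$. So if the product were of geometric origin, $\cQ^X$ would be too.
\end{proof}

\section{Two degenerations of the quantum product}\label{s:proof}
This section contains the proof of Theorem~\ref{t:mon}. We use a region of parameters in which the spectrum of $U_\tau$ separates into three small eigenvalues, coming from $\Pp^2$, and $r$ large ones. This behavior of the spectrum is known; see \cite{Bay,GS}.

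\subsection{Gromov--Witten invariants of $X_r$}
Let $L,E_1,\dots,E_r$ be the classes of a line and of the exceptional curves, so that $c=3L-\sum E_i$. For $\beta=dL-\sum m_iE_i\neq0$, let $N_\beta$ be the genus zero invariant with $c\cdot\beta-1$ point insertions. We need two facts.

\begin{enumerate}
\item[(a)] We have $N_L=N_{E_i}=1$. If $N_\beta\ne0$ and $\beta$ is not one of the $E_i$, then $d>0$ and $0\le m_i\le d$ for all $i$. See \cite{GP}; the upper bound holds because $L-E_i$ is nef.
\item[(b)] The big quantum product of a smooth projective toric variety converges near the large radius limit \cite[Theorem~1.3]{Ir1}.
\end{enumerate}

The surface $X_r$ is deformation equivalent to a toric surface. So (a) and (b) give a constant $C$ with $|N_\beta|\le C^d\,(c\cdot\beta-1)!$ whenever $d>0$. Put
\[
Q=e^{\tau_2\cdot L},\qquad q_i=e^{\tau_2\cdot E_i},\qquad\text{so that}\quad e^{\tau_2\cdot\beta}=Q^d\prod_i q_i^{-m_i}.
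\]
By (a), the set $\cU$ contains every $\tau$ for which $|t_4|<1$ and $|Q|\prod_i\max(1,|q_i|^{-1})$ is small enough. Domains of absolute convergence are logarithmically convex, so $\cU$ and $\cU\cap H^2$ are connected.

From now on take $\tau\in H^2$. Fix distinct nonzero numbers $q_1,\dots,q_r$, put $Q=s^3$, and write $U(s)$ for $U_\tau$. Then
\begin{equation}\label{e:U}
(U(s)\alpha,\alpha')=(c\cup\alpha,\alpha')+\sum_{\beta\ne0}(c\cdot\beta)\,\langle\alpha,\alpha'\rangle_{0,2,\beta}\;s^{3d}\prod_iq_i^{-m_i}.
\end{equation}
This is holomorphic near $s=0$. The term of class $\beta$ changes the complex degree by $1-c\cdot\beta$. The terms with $d=0$ add up to the operator $M$ which sends $E_i$ to $-q_iE_i$ and kills $1$, $L$ and $p$.

\subsection{An example: the plane}\label{s:plane}
Let $r=0$ and $Q=1$. The operator $U_\tau$ is
\[
U_{\Pp^2}:\quad 1\mapsto3L,\quad L\mapsto3p,\quad p\mapsto3 .
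\]
Hence $R=(U_{\Pp^2}^2+\lambda U_{\Pp^2}+\lambda^2)/(27-\lambda^3)$, and \eqref{e:rank2} reads
\[
(27-\lambda^3)\,x'=-\lambda^2x+3\lambda y,\qquad (27-\lambda^3)\,y'=-9x+\lambda^2y .
\]
Eliminating $x$ gives the equivalent equation
\begin{equation}\label{e:PF}
(\lambda^3-27)\,y''+3\lambda^2y'+\lambda y=0 .
\end{equation}

This is the Picard--Fuchs equation of the elliptic pencil $x_1+x_2+1/(x_1x_2)=\lambda$. The pencil has fibers of type $I_1$ at the three roots of $\lambda^3=27$ and a fiber of type $I_9$ at infinity \cite[\S3.1]{AKO}. Choose periods $y_1,y_2$ over an integral basis of cycles so that $\im(y_2/y_1)>0$ and the positive loop about $\infty$ acts by $T^9$. Call the resulting monodromy representation $\rho_0$. Its image lies in $\SL_2(\Z)$, and it is Zariski dense because the pencil is not isotrivial. The counterclockwise circle $|\lambda|=4$ acts by $T^{-9}$.

\subsection{The small eigenvalues}\label{s:inner}
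Define
\[
\widetilde U(s)=s^{-1}s^{\mu}\,U(s)\,s^{-\mu}.
\]
If $f$ solves \eqref{e:second} for $U(s)$, then $s^\mu f(s\lambda)$ solves it for $\widetilde U(s)$.

Passing to $\widetilde U(s)$ multiplies the term of class $\beta$ in \eqref{e:U} by $s^{-c\cdot\beta}$. Its monomial becomes $\prod_i(s/q_i)^{m_i}$. By (a), the terms which do not tend to zero with $s$ are the classical term and those of the classes $E_i$ and $L$. (The classes $dL$ with $d\ge2$ do not contribute, for degree reasons.) With respect to $V=\langle1,L,p\rangle\oplus\langle E_1,\dots,E_r\rangle$ we get
\[
\widetilde U(s)=\begin{pmatrix}U_{\Pp^2}+O(s)&O(1)\\O(1)&-s^{-1}\operatorname{diag}(q_i)+O(1)\end{pmatrix}.
\]
Block inversion gives, as $s\to0$,
\begin{equation}\label{e:limit}
\begin{gathered}
s^r\det(\widetilde U(s)-\lambda)\longrightarrow(27-\lambda^3)\prod_i(-q_i),\\
(\widetilde U(s)-\lambda)^{-1}\longrightarrow(U_{\Pp^2}-\lambda)^{-1}\oplus0 .
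\end{gathered}
\end{equation}
The first limit is locally uniform on $\C$, and the second is locally uniform on $\{\lambda^3\ne27\}$.

Thus $U(s)$ has three eigenvalues $3s\xi+o(s)$, where $\xi^3=1$. On the other hand, $U(0)=(c\,\cup)+M$ has the simple eigenvalues $-q_1,\dots,-q_r$. So the remaining $r$ eigenvalues of $U(s)$ tend to these numbers. In particular the eigenvalues are distinct for small $s\ne0$. The sets $\cU^\circ$ and $\cU^\circ\cap H^2$ are therefore complements of proper analytic subsets in connected manifolds. This proves the first sentence of Theorem~\ref{t:mon}.

\begin{lem}\label{l:inner}
For small $s\neq0$, the monodromy representation of $\Ll_\tau$ over the disc $|\lambda|\le4|s|$ is conjugate to $\rho_0$.
\end{lem}

\begin{proof}
By \eqref{e:limit}, the system \eqref{e:rank2} for $\widetilde U(s)$ converges to the system of Section~\ref{s:plane}. Hence its monodromy representation $\rho_s$, along three fixed generating loops in $|\lambda|\le4$, converges to $\rho_0$. By isomonodromy, the character of $\rho_s$ is independent of $s\ne0$. So it equals the character of $\rho_0$. Since $\rho_0$ is irreducible, the two representations are conjugate.
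\end{proof}

\subsection{The large eigenvalues}
Fix $\eta$ with $0<\eta<\min|q_i|$. Let $\gamma_0$ be the counterclockwise circle $|\lambda|=\eta$. Choose positive loops $\gamma_1,\dots,\gamma_r$ about $-q_1,\dots,-q_r$, lying in $|\lambda|\ge\eta$, such that $\gamma_0\gamma_1\cdots\gamma_r$ is homotopic to a large counterclockwise circle. For small $s$, let $A_i(s)$ be the monodromy matrix along $\gamma_i$ of the system \eqref{e:rank2} for $U(s)$. It is holomorphic at $s=0$.

\begin{lem}\label{l:outer}
For small $s$ there is a nonzero nilpotent matrix $n$, depending on $s$, such that
\[
A_0(s)=1-9n,\qquad A_1(s)=\dots=A_r(s)=1+n .
\]
\end{lem}

\begin{proof}
First let $s=0$. Write $f=x\cdot1+h+y\cdot p$ with $h\in H^2$. The three components of \eqref{e:second} are
\[
\lambda x'=x,\qquad x'c+(M-\lambda)h'=0,\qquad (\lambda y)'=c\cdot h' .
\]
Therefore $x=a\lambda$ and $h'=a\big(3L/\lambda-\sum_iE_i/(\lambda+q_i)\big)$ for a constant $a$. Consequently
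\[
\lambda y=a\Big(9\log\lambda-\sum_{i=1}^r\log(\lambda+q_i)\Big)+b
\]
for a constant $b$. This proves the lemma for $s=0$.

By isomonodromy, the tuples $(A_0(s),\dots,A_r(s))$ with $s\ne0$ are conjugate to one another. Letting $s\to0$, we see that every word in the $A_i(s)$ has trace $2$. They therefore generate a group of unipotent matrices. Such a subgroup of $\SL_2(\C)$ lies in a one-parameter unipotent subgroup. Hence $A_i(s)=1+a_i\,n(s)$ for a nonzero nilpotent matrix $n(s)$. The point $(a_0:\dots:a_r)$ is invariant under conjugation, so it does not depend on $s\ne0$. Letting $s\to0$ again shows that it is $(-9:1:\dots:1)$.
\end{proof}

\subsection{Conclusion of proof}
Take $s$ small and nonzero. Use the basis supplied by Lemma~\ref{l:inner}, in which the monodromy about the small eigenvalues is $\rho_0$. The annulus $4|s|\le|\lambda|\le\eta$ contains no eigenvalue. So, after transporting the basis across it, $\gamma_0$ acts by $T^{-9}$. By Lemma~\ref{l:outer}, each of $\gamma_1,\dots,\gamma_r$ acts by $T$. The loop $(\gamma_0\gamma_1\cdots\gamma_r)^{-1}$ is a positive loop about $\infty$, and it acts by $T^{9-r}$. Together with the properties of $\rho_0$, this gives (1)--(3) at one point of $\cU^\circ$.

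The set $\cU^\circ$ is connected, and the complements of the spectra form a fiber bundle over it. By isomonodromy, (1)--(3) hold at every point of $\cU^\circ$. Theorem~\ref{t:mon} is proved. \qed

\section{Algebraic families of connections}
We now prove Theorem~\ref{t:B}. Throughout this section $X=X_r$ with $r\ge10$. For $\tau\in\cU^\circ$, let $Z_\tau\subset\Pp^1$ consist of $\infty$ and the eigenvalues of $U_\tau$. It has $N=r+4$ points. By Theorem~\ref{t:mon}, the projective local monodromy of $\Ll_\tau$ has infinite order at each of them. Let $[Z_\tau]$ be the corresponding point in the moduli space of $N$ unordered points on $\Pp^1$. We compare the number of moduli of $[Z_\tau]$ in small quantum cohomology with the number that an algebraic family allows.

\subsection{Moduli in small quantum cohomology}

\begin{lem}\label{l:rank}
The map $\tau\mapsto[Z_\tau]$ on $\cU^\circ\cap H^2$ has generic rank at least $r$.
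\end{lem}

\begin{proof}
In the setting of Section~\ref{s:inner}, let $u_i$ be the eigenvalue near $-q_i$. Let $v$ and $v'$ be those near $3s$ and $3s\xi$, where $\xi=e^{2\pi i/3}$. The ratios $(u_i-v)/(v'-v)$ are cross-ratios of points of $Z_\tau$. As $s\to0$,
\[
s\,\frac{u_i-v}{v'-v}\longrightarrow\frac{-q_i}{3(\xi-1)},
\]
locally uniformly in $(q_1,\dots,q_r)$. So for small fixed $s$ these $r$ ratios have nonzero Jacobian with respect to the $q_i$. The lemma follows, because $\cU^\circ\cap H^2$ is connected.
\end{proof}

\subsection{Moduli in an algebraic family}
We use the theorem of Corlette and Simpson \cite{CS}, in the extended form due to Loray, Pereira and Touzet.

\begin{thm}[{\cite[Corollary~B]{LPT}}]\label{t:CS}
Let $P$ be a smooth connected quasi-projective variety. Let $\rho:\pi_1(P)\to\SL_2(\C)$ be a representation which is not virtually abelian. Then the projectivization of $\rho$ is either pulled back by a morphism to an orbicurve, or pulled back from a tautological representation by a morphism to a polydisk Shimura modular orbifold.
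\end{thm}

A tautological representation either is unitary or is the action on one of the factors of the polydisk. In the latter case, projection to that factor is a period map.

\begin{prop}\label{p:moduli}
Let $B$ and $\cN$ be as in Theorem~\ref{t:B}. Consider all $\tau\in\cU^\circ$ such that $\cQ_\tau$ is a subquotient of $\cN_b=\cN|_{\{b\}\times\Gm}$ for some $b\in B$. The corresponding points $[Z_\tau]$ lie in a countable union of subvarieties of dimension less than $r$.
\end{prop}

\begin{proof}
By Noetherian induction, it suffices to treat the points $b$ in a dense open subset of an irreducible $B$. We may thus replace $B$ by any connected affine variety which is \'etale over it.

\smallskip\noindent\emph{Step 1: Laplace transform.}
Regard $\cN$ as a holonomic module over $\mathcal D_B\otimes\mathcal A$, that is, as a $\mathcal D$-module on the product of $B$ with the $\lambda$-line. On a dense open subset $P$ it is a vector bundle with flat connection. Let $\mathbb M$ be its local system of solutions. After shrinking $B$, the map $P\to B$ is a topological fiber bundle whose fibers $P_b$ are punctured lines.

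The $\mathcal O_B$-module structure of $\cN$ has not changed. Hence $\mathbb M|_{P_b}$ is the solution sheaf of the $\mathcal A$-module $\cN_b$. If $\cQ_\tau$ is a subquotient of $\cN_b$, then Lemma~\ref{l:FL} shows that $\Ll_\tau$ is a constituent of $\mathbb M|_{P_b}$. In particular $P_b$ is then disjoint from $Z_\tau$.

\smallskip\noindent\emph{Step 2: extension to $P$.}
The image of $\pi_1(P_b)$ is a normal subgroup of $\pi_1(P)$, with quotient $\pi_1(B)$. This quotient permutes the finitely many isomorphism classes of irreducible constituents of $\mathbb M|_{P_b}$. After a finite \'etale cover of $B$, it fixes each of them. By Schur's lemma, the projectivizations of the rank two constituents extend to representations
\[
\sigma_1,\dots,\sigma_k:\pi_1(P)\to\PGL_2(\C).
\]
By parallel transport, these account for the rank two constituents on every fiber.

The obstruction to lifting $\sigma_j$ to $\SL_2(\C)$ lies in $H^2(P,\Z/2)$. The geometric generic fiber of $P\to B$ is an affine curve, so its second \'etale cohomology vanishes. The obstructions therefore vanish after a further \'etale base change. We may assume that each $\sigma_j$ lifts.

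Let $\sigma$ be one of the $\sigma_j$ whose restriction to some fiber is the projective monodromy of some $\Ll_\tau$. Then $\sigma$ is Zariski dense and is not unitary. By Corollary~\ref{c:noperiod}, the second case of Theorem~\ref{t:CS} cannot occur. Thus $\sigma$ is the pullback of a representation $\bar\sigma$ by a morphism $\phi:P\to\Sigma$ to an orbicurve.

\smallskip\noindent\emph{Step 3: counting branch points.}
The following count is of the kind used to classify algebraic isomonodromic deformations \cite{Dor,Dia}. Let $(b,\tau)$ be any pair such that $\sigma|_{P_b}$ is the projective monodromy of $\Ll_\tau$. The map $\phi|_{P_b}$ is not constant. It extends to a map $\phi_b:\Pp^1\to\overline\Sigma$ of some degree $\delta$, where $\overline\Sigma$ is the smooth compactification of the coarse curve. In particular $\overline\Sigma\cong\Pp^1$.

For $y\in\overline\Sigma$, let $e_y\in\{1,2,\dots,\infty\}$ be the order of the local monodromy of $\bar\sigma$ at $y$. The set $F=\{y:e_y>1\}$ is finite and does not depend on $b$. The local monodromy of $\sigma|_{P_b}$ has infinite order on $Z_\tau$ and is trivial elsewhere. It follows that
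\begin{itemize}
\item $Z_\tau$ is the full preimage under $\phi_b$ of $\{y:e_y=\infty\}$;
\item if $e_y<\infty$, all ramification indices over $y$ are divisible by $e_y$.
\end{itemize}

Let $\ell\ge1$ be the number of points with $e_y=\infty$, and put
\[
\kappa=-2+\sum_{y\in F}(1-1/e_y).
\]
If $\kappa\le0$, the orbifold fundamental group of signature $(e_y)$ is virtually abelian. It surjects onto the image of $\bar\sigma$, so this is impossible. Hence $\kappa>0$. This forces $\kappa\ge1/6$ if $\ell=1$, $\kappa\ge1/2$ if $\ell=2$, and $\kappa\ge\ell-2$ if $\ell\ge3$. In all cases $\kappa\ge\ell/6$. Since $N\le\ell\delta$, we obtain
\[
\delta\kappa\ge N/6>2 .
\]

Let $m$ be the number of branch points of $\phi_b$ outside $F$. The Riemann--Hurwitz formula gives
\[
2\delta-2\ \ge\ (\ell\delta-N)+\sum_{1<e_y<\infty}\delta(1-1/e_y)+m\ =\ \delta(\kappa+2)-N+m .
\]
Therefore $m\le N-2-\delta\kappa<N-4=r$. There are only finitely many covers of a given degree with given branch points. So for fixed $\delta$ and $m$, the covers $\phi_b$ lie in a Hurwitz space of dimension at most $m$. The cover determines $[Z_\tau]$, and the proposition follows.
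\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:B}]
By Lemma~\ref{l:rank}, the preimage in $\cU^\circ\cap H^2$ of a subvariety of dimension less than $r$ is a proper analytic subset. The complement of $\cU^\circ\cap H^2$ in $\cU\cap H^2$ is also a proper analytic subset. Now apply Proposition~\ref{p:moduli}.
\end{proof}

\section{A homological formulation}
Let $Y$ be a smooth quasi-projective variety of dimension $n$. We call a regular function $W$ on $Y$ an \emph{algebraic Lefschetz fibration} if it satisfies two conditions. First, its critical points are nondegenerate and have distinct critical values. Second, it is topologically locally trivial over $\C$, apart from Milnor balls around these points. The second condition holds, for example, if $W$ is proper.

We recall the relevant Picard--Lefschetz theory \cite{AGV,Sei}. A distinguished system of thimbles $e_1,\dots,e_m$ is a basis of $\Lambda=H_n(Y,W^{-1}(\lambda);\Z)$. The Seifert form $\chi$ on $\Lambda$ satisfies $\chi(e_i,e_i)=1$, and $\chi(e_j,e_i)=0$ for $j>i$. It is the Euler form of the directed Fukaya category of $W$, whenever that category is defined. It is unchanged when $(Y,W)$ is replaced by $(Y\times\C,W+x^2)$. For even $n$, the monodromies about the critical values are
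\begin{equation}\label{e:PL}
T_i(v)=v-\langle e_i,v\rangle e_i,\qquad\text{where}\quad\langle a,b\rangle=\chi(a,b)-\chi(b,a).
\end{equation}
The product $T_1\cdots T_m$ is the monodromy along a large circle, with the same orientation as the small loops.

\begin{thm}\label{t:C}
Let $X$ be a rational surface with $K_X^2<0$. Then $K_0(X)$, with its Euler form, is not isomorphic to $(\Lambda,\chi)$ for any algebraic Lefschetz fibration. In particular, $D^b(X)$ is not the derived directed Fukaya category of such a fibration.
\end{thm}

\begin{proof}
Suppose that there is an isomorphism. After adding a square to $W$, we may assume that $n$ is even.

We first identify $S=T_1\cdots T_m$. For $v\in\Lambda$, put $v_k=T_k\cdots T_mv$ and $v_{m+1}=v$. The triangularity of $\chi$ and \eqref{e:PL} give
\[
\chi(e_k,Sv)=\chi(e_k,v_k)=\chi(v_{k+1},e_k)=\chi(v,e_k).
\]
So $S$ is the Serre operator, which on $K_0(X)$ is the tensor product with $K_X$.

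Put $\deg v=-K_X\cdot c_1(v)$. By Riemann--Roch,
\[
\langle a,b\rangle=\rk a\,\deg b-\rk b\,\deg a .
\]
The monodromy therefore acts on the quotient $(\rk,\deg):\Lambda\otimes\R\to\R^2$. This defines a rank two local system $\Ll$ with monodromy in $\SL_2(\R)$. It is irreducible over $\C$, because the images of the $e_i$ span $\R^2$. By the exact sequence of the pair $(Y,W^{-1}(\lambda))$, it is a constituent of the local system $H_{n-1}(W^{-1}(\lambda),\C)$. It is also self-dual, so it has a period map by Lemma~\ref{l:period}(1).

Use the coordinate $w=\deg/\rk$. An irreducible representation has at most one invariant Hermitian form up to scale. So the invariant disc $D$ is $\{\im w>0\}$ or $\{\im w<0\}$. The transvection \eqref{e:PL} along $(\rk,\deg)=(0,1)$ is $w\mapsto w+1$. Every $T_i$ acting nontrivially on $\R^2$ is conjugate to it in $\SL_2(\R)$. On the other hand, the equally oriented loop about $\infty$ acts by $S^{-1}$, which is $w\mapsto w+K_X^2$. By Lemma~\ref{l:period}(2), these two loops force opposite choices of $D$. This is a contradiction.
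\end{proof}

\appendix
\section{On the bound $K^2<0$}
Here we prove Theorem~\ref{t:A}(2), which shows that both hypotheses of Theorem~\ref{t:A}(1) are needed. We use two elementary examples of geometric origin. The connection $\partial_\zeta+u$ comes from a point with $W=u$. The quantum connection of $\Pp^1$ comes, up to a twist by $\zeta^{1/2}$, from $W=x+q/x$ on $\Gm$. Taking a tensor product settles the case of $\Pp^1\times\Pp^1$.

\subsection{The surfaces $X_r$ with $r\le9$}
We work with the system \eqref{e:rank2} for $\widetilde U(s)$. Let $(f_1,f_2)$ be the basis used in the proof of Theorem~\ref{t:mon}, and let $y_1,y_2$ be the $y$-components of these solutions. Since $\rho_0$ is irreducible, the matrix conjugating $\rho_s$ to $\rho_0$ is unique up to scale and depends continuously on $\rho_s$. After rescaling, $y_1$ and $y_2$ therefore converge to the periods of Section~\ref{s:plane} as $s\to0$.

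\begin{lem}\label{l:upper}
If $r\le9$ and $s\neq0$ is small, then $w=y_2/y_1$ takes values in the upper half-plane.
\end{lem}

\begin{proof}
Choose four small disjoint discs centered at $\infty$ and at the roots of $\lambda^3=27$. For small $s$ they contain all the singular points. The $r$ large eigenvalues lie in the disc at $\infty$. On the compact complement of the open discs, the claim follows from the convergence to periods and the equivariance under $\SL_2(\Z)$.

Now fix one of the discs. After a change of basis in $\SL_2(\Z)$, the positive loops about its singular points all act by powers $T^k$ with $k\ge0$. For the disc at $\infty$, this is where we use $r\le9$. In particular $y_1$ is single-valued on the disc.

At a simple eigenvalue with unit eigenvector $e$, the residue of $R\mu$ is $v\mapsto-(e,\mu v)e$. This is nilpotent, since $(e,\mu e)=0$. At $\infty$ we have
\[
(R1,p)=-\lambda^{-1}+O(\lambda^{-3}),\qquad(R1,1)=O(\lambda^{-3}),\qquad(Rp,p)=O(\lambda^{-2}).
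\]
So the system satisfied by $(x/\lambda,\lambda y)$ has at most a simple pole at $\infty$, again with nilpotent residue. On the disc at $\infty$ we replace $y_j$ by $\lambda y_j$, which does not change $w$. In all cases the $y_j$ then have at most logarithmic growth at the singular points. Hence $y_1$ is holomorphic on the whole disc. Moreover, if $t$ is a local coordinate at a singular point with monodromy $T^k$, then $y_2-\frac{k}{2\pi i}\,y_1\log t$ is holomorphic there.

The limit of $y_1$ as $s\to0$ has no zero in the closed disc. Indeed, away from the center it is a period of an elliptic curve over a nonzero cycle. At the center it is nonzero because the exponents of \eqref{e:PF} are $(0,0)$ at the finite singular points and $(1,1)$ at $\infty$. By the argument principle, $y_1$ has no zero in the disc for small $s$.

It follows that $e^{2\pi iw}$ is holomorphic on the disc, and vanishes to order $k$ at a point with monodromy $T^k$. Its modulus is less than $1$ on the boundary. By the maximum principle, the same holds inside.
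\end{proof}

The argument is locally uniform in the $q_i$, so it applies on a nonempty open subset of $H^2(X,\C)$. For such $\tau$, the map $w$ and the integral monodromy define a family of elliptic curves with local system $\Ll_\tau$. The proof shows that its $j$-invariant is meromorphic on $\Pp^1$. By Kodaira's construction \cite{Kod}, the family is a Zariski open subset $Y$ of an algebraic elliptic surface with a section. Let $W$ be its projection to the $\lambda$-line.

The system \eqref{e:rank2} has regular singularities, so it is determined by $\Ll_\tau$. Thus $\mathcal S_\tau$ is a constituent of a Gauss--Manin system of $W$. By Lemma~\ref{l:FL}, the remaining constituents of the connection $\cQ_\tau$ have the form $\partial_\zeta+u$. Hence $\cQ_\tau$ is of geometric origin.

\subsection{Irrational surfaces}
Let $\tau\in H^2(X,\C)$. After a deformation, $X$ is the blow-up of a minimal surface in distinct very general points.

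Suppose first that $X$ is not uniruled. Then the minimal surface has nef canonical class, and none of its rational curves passes through these points. So the only classes contributing to the quantum product are those of the exceptional curves, and there is no question of convergence. The filtration $H^4\subset H^2\oplus H^4\subset V$ is preserved by $U_\tau$ and $\mu$. On each graded piece $\mu$ is an integer scalar. Hence every constituent of $\cQ_\tau$ has the form $\partial_\zeta+u$.

Suppose finally that $X$ is ruled over a curve of positive genus, with fiber class $F$. All rational curves lie in fibers, and only finitely many classes contribute to the small quantum product. Put $q=e^{\tau\cdot F}$. Then
\[
U_\tau F=2p,\qquad U_\tau p=2qF .
\]
So $V_1=\langle F,p\rangle$ and its orthogonal complement $V_2\supset V_1$ are preserved by $U_\tau$ and $\mu$. On $V_1$ and on $V/V_2$, the connection is the quantum connection of $\Pp^1$ twisted by $\zeta^{\pm1/2}$. On $V_2/V_1$ we have $\mu=0$, so the constituents there have the form $\partial_\zeta+u$. Thus $\cQ_\tau$ is of geometric origin, and Theorem~\ref{t:A}(2) is proved. \qed

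\end{document}
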